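\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\sO}{\mathscr O}
\newcommand{\sL}{\mathscr L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ff}{\mathbf f}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\rb}{\overline\rho}
\newcommand{\Lb}{\overline L}
\newcommand{\Yb}{\overline Y}
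\newcommand{\st}{\mathrm{st}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\fl}{\mathrm{fl}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Congruence modules and multiplicities at ramified primes]{Congruence modules and multiplicities for weight two Hilbert modular forms at ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ff$ be a Hilbert newform of parallel weight two and squarefree level, and let $p$ be an odd prime satisfying the Taylor--Wiles hypothesis. We allow $p$ to be arbitrarily ramified in the base field, and to divide the level or the discriminant of the quaternion algebra. We prove the Pollack--Weston formula for quantitative level lowering at every place. For Shimura sets, and for Shimura curves when Ihara's lemma is known, we show that the Hecke algebra is the full endomorphism ring of the Hecke module, so that the cohomological and ring-theoretic congruence modules agree. We also express the mod $p$ multiplicity as a product of local terms. The proofs rest on a vanishing theorem for Kisin's moduli of finite flat models over an arbitrary $p$-adic field.
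\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ribet and Takahashi \cite{RT97} showed that the degree of a Shimura curve parametrization of an elliptic curve drops by Tamagawa factors when primes are added to the discriminant. Pollack and Weston \cite[Conjecture 1.4]{PW11} conjectured the same behaviour for congruence numbers. The first statement concerns a Hecke module and the second a Hecke algebra. One can pass between them when the module is free, but in general it is not.

Let $F$ be a totally real field and $p$ an odd prime. Let $\ff$ be a Hilbert newform over $F$ of parallel weight two, trivial central character and squarefree level $\nn$, with Galois representation $\rho_\ff\colon G_F\to\GL_2(\OO)$ and residual representation $\rb$. A set $Q$ of places dividing $\nn$ determines a quaternion algebra, ramified at $Q$ and at either all real places ($Q$ is \emph{definite}) or all but one. Let $M_Q$ be the corresponding module of automorphic forms and $\TT^Q$ its Hecke algebra, both localized at the maximal ideal $\mm$ of $\ff$ (see Section~\ref{sec:forms}). They have congruence modules $\Psi(M_Q)$ and $\Psi(\TT^Q)$ at $\ff$.

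For $v\mid\nn$, the restriction $\rho_\ff|_{G_v}$ is an unramified twist of an extension of $\OO$ by $\OO(1)$. The valuation of its Kummer class is a nonzero element of $\OO$, whose $\varpi$-adic order is the \emph{Tamagawa exponent} $c_v$. We call $v\mid \nn$ \emph{trivial} if $\rb|_{G_v}$ is scalar.

Suppose first that $p$ is unramified in $F$ and prime to $\nn$. At minimal level, Manning \cite{Man21} proved that each trivial place in $Q$ doubles the mod $p$ multiplicity, and that $\TT^Q=\End_{\TT^Q}(M_Q)$. B\"ockle, Khare and Manning \cite{BKM1,BKM2} related the latter property to the equality of the two congruence modules and studied the variation of $\Psi(\TT^Q)$ by patching. At non-minimal level, Moakher \cite{Moa} proved that $\Psi(M_Q)\cong\Psi(\TT^Q)$ provided $Q$ contains one or two non-trivial places, according to the parity of $[F:\QQ]$. He also showed that $M_Q$ is free exactly when $Q$ has no trivial place. These works all use that the deformation rings above $p$ are formally smooth. When $p$ ramifies, a Galois representation can have a family of finite flat models of large dimension, and the rings are singular.

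We remove both the conditions at $p$ and the auxiliary non-trivial places. Throughout we assume:
\begin{enumerate}
\item[(TW)] $\rb|_{G_{F(\zeta_p)}}$ is absolutely irreducible and, if $p=5$, its projective image is not $\mathrm{PSL}_2(\mathbb F_5)$.
\end{enumerate}
For statements about $M_Q$ we also need Ihara's lemma, and assume:
\begin{enumerate}
\item[(Ih)] $Q$ is definite, or the image of $\rb$ contains a conjugate of $\SL_2(\mathbb F_p)$.
\end{enumerate}

\begin{maintheorem}\label{A}
Let $Q$ be any set of places dividing $\nn$.
\begin{enumerate}
\item The map $R^Q\to\TT^Q$ from the Galois deformation ring of \S\ref{ss:patching} is an isomorphism.
\item For every $v\mid\nn$ outside $Q$, including $v\mid p$,
\[\ell_\OO\big(\Psi(\TT^Q)\big)=\ell_\OO\big(\Psi(\TT^{Q\cup\{v\}})\big)+c_v.\]
\item Under \textup{(Ih)}, we have $\TT^Q=\End_{\TT^Q}(M_Q)$ and $\Psi(M_Q)\cong\Psi(\TT^Q)$.
\end{enumerate}
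\end{maintheorem}

For definite $Q$, the first assertion of (3) says that theta series span the $Q$-new Hilbert modular forms with integral Fourier coefficients, locally at $\mm$. This is the integral form of Eichler's basis problem, which Emerton \cite{Eme02} solved for prime level over $\QQ$.

Next we describe the multiplicities. Put $d_v=[F_v:\QQ_p]$ if $v\mid p$ and $d_v=0$ otherwise. For $v\mid p$ prime to $\nn$, let $\delta_v$ be the dimension of the \emph{Kisin variety}, which parametrizes the finite flat models of $\rb|_{G_v}$ with cyclotomic determinant and Frobenius trace $a_v(\ff)\bmod\varpi$.

\begin{maintheorem}\label{B}
Assume \textup{(Ih)}. Then $\dim_kM_Q/\mm M_Q=\prod_{v\mid p\nn}\mu_v$, where:
\begin{itemize}
\item for $v\mid\nn$ non-trivial, $\mu_v=1$;
\item for $v\mid\nn$ trivial, $\mu_v=d_v+2$ if $v\in Q$, and $\mu_v=d_v+1$ if $v\notin Q$;
\item for $v\mid p$ prime to $\nn$, $\mu_v$ is the minimal number of generators of the module of sections of the Hodge bundle of \S\ref{ss:BT}. It equals $1$ if $\delta_v=0$, and is always at least $\binom{\delta_v+p-1}{p-1}$.
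\end{itemize}
Moreover, the following are equivalent:
\begin{enumerate}
\item $M_Q$ is free over $\TT^Q$;
\item $\TT^Q$ is Gorenstein;
\item every $\delta_v$ is zero, and no trivial place lies in $Q$ or divides $p$.
\end{enumerate}
\end{maintheorem}

Both theorems depend on a local result.

\begin{maintheorem}\label{C}
Let $K/\QQ_p$ be any finite extension, with $p$ odd. Let $R^{\mathrm{BT}}$ be the framed Barsotti--Tate deformation ring, with cyclotomic determinant, of a representation $\bar r\colon G_K\to\GL_2(k)$. Let $T\in R^{\mathrm{BT}}[1/p]$ be the trace of the crystalline Frobenius. Then $R^{\mathrm{BT}}[T]$ is the normalization of $R^{\mathrm{BT}}$, and it is Cohen--Macaulay.
\end{maintheorem}

Kisin \cite{Kis09} resolved $R^{\mathrm{BT}}$ by the moduli of finite flat models and deduced $R=\TT$ up to $p$-torsion. Cohen--Macaulayness, which gives the integral statement, was proved for ordinary deformation rings by Snowden \cite{Sno18}. For unramified $K$, Le Hung, M\'ezard and Morra \cite{LMM} proved it for the normalizations of tame potentially Barsotti--Tate rings, and Kansal and Savoie \cite{KS} for the normalized components of the Emerton--Gee stack. The latter authors also expect patched modules to be direct images of self-dual line bundles from moduli of Breuil--Kisin modules. Theorem~\ref{thm:module} is a statement of this kind.

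\begin{example}
Take a semistable elliptic curve $A/\QQ$, supersingular at $p\geq7$, with surjective mod $p$ representation. Let $F$ be a solvable totally real Galois field, linearly disjoint from $\QQ(A[p])$, with $A[p]\subset A(F_v)$ for $v\mid p$. Let $\ff$ correspond to $A_{/F}$, and let $e$ be the ramification index of $v$. In the trees of the proof of Lemma~\ref{lem:paving}, every tuple of vertices at distance $e/(p+1)$ from the standard vertices lies in the Kisin variety. So $\delta_v\geq d_v/(p+1)$, and multiplicity one fails although $A$ has good reduction above $p$.
\end{example}

\begin{remark}
We do not treat $p=2$ or remove (TW). Unlike \cite{Moa}, we assume that the level is squarefree and the central character trivial, as in the conjecture of Pollack and Weston. Our hypothesis at $p=5$, which comes from \cite{BD14}, is also stronger than his.
\end{remark}

\subsection*{Strategy of the proof}
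Each local deformation ring has a projective modification $Y$ whose dualizing sheaf is the square of a globally generated line bundle $\sL$. We show that the powers of $\sL$ have no higher cohomology and that $H^0(\sL)^{\otimes2}\to H^0(\sL^2)$ is onto. In the Barsotti--Tate case we use a Koszul resolution, as \cite{Sno18,LMM} do. To handle arbitrary ramification we work on the whole affine Grassmannian of $\SL_2$. There the cohomological amplitude of a bundle is at most half its weight (Lemma~\ref{lem:weight}), and the equations of a Breuil--Kisin module have weight two.

When $Y$ is regular, Manning's self-duality argument identifies the patched module with $H^0(\sL)$, once we know that Kisin varieties have no connected double covers. Its pairing with values in the dualizing module is then surjective. This surjectivity passes to non-minimal level by Ihara's lemma and Nakayama's lemma, and it implies the main theorems.

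\subsection*{Notation}
We write $\OO$ for the ring of integers of a sufficiently large finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field $k$. The cyclotomic character is $\epsilon$, so $\det\rho_\ff=\epsilon$. A finite place $v$ has decomposition group $G_v$ and norm $q_v$. We put $M^*=\Hom_\OO(M,\OO)$, and write $M^{\mathrm{tf}}$ for the torsion-free quotient and $\ell_\OO$ for length. Structure sheaves are denoted by $\sO$.

\section{Spaces of quaternionic forms}\label{sec:forms}

\subsection{Setting}
Let $\Sigma$ be the set of places dividing $p\nn$. A \emph{type} $\tau$ gives each $v\mid\nn$ one of the labels $\st$, $\Iw$, $\old$, and gives the other places of $\Sigma$ the label $\fl$. Let $D$ be a quaternion algebra whose finite ramified places are those labelled $\st$, and which is split at no more than one real place. We take trivial central character, level $\Gamma_0(v)$ at the places labelled $\Iw$, and maximal level elsewhere.

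If $D$ is definite, let $H$ be the module of $\OO$-valued functions on the Shimura set. Otherwise, the first cohomology of the Shimura curve localized at $\rb$ is the tensor product of a rank two Galois representation with a Hecke module, and we let $H$ be that module. For each place labelled $\old$, extend scalars from $\OO[T_v]$ to $\OO[T_v,U_v]/(U_v^2-T_vU_v+q_v)$. Finally, localize at
\[\mm=\big(\varpi,\ T_v-a_v(\ff)\ (v\nmid\nn),\ U_v-a_v(\ff)\ (v\mid\nn)\big).\]
Call the result $M^\tau$, and let $\TT^\tau\subset\End_\OO(M^\tau)$ be generated by all these operators, including those above $p$. For the type which is $\st$ on $Q$ and $\Iw$ at the other divisors of $\nn$, we obtain $M_Q$ and $\TT^Q$.

By multiplicity one, $M^\tau[1/p]$ is free of rank one over $\TT^\tau[1/p]$. The usual pairing, twisted by the Atkin--Lehner involutions, makes $M^\tau$ self-dual as a $\TT^\tau$-module. At a place labelled $\old$ we extend this pairing by the linear form ``coefficient of $U_v$''.

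Elliptic elements of order $p$ do no harm, here or in the patching construction. Indeed, by \cite[Lemma 4.11]{DDT} there is a place $a\notin\Sigma$ with $q_a\not\equiv1\bmod p$ and $T_a^2-(q_a+1)^2\notin\mm$. At level $\Gamma_0(a)$ the isotropy groups have order prime to $p$, and the localized module is the sum of two copies of ours.

Let $\lambda_\ff\colon\TT^Q\to\OO$ be the augmentation of $\ff$, with kernel $\mathfrak p$ and idempotent $e_\ff\in\TT^Q[1/p]$. For $M=M_Q$ or $M=\TT^Q$, the congruence module is
\[\Psi(M)=\operatorname{coker}\big(M[\mathfrak p]\to(M/\mathfrak pM)^{\mathrm{tf}}\big).\]
It is cyclic, and its length is the least $n$ such that $\varpi^ne_\ff$ preserves $M$.

\subsection{Raising the level}
Suppose that $\tau'$ is obtained from $\tau$ by changing the label at $v$ from $\Iw$ to $\old$. The first degeneracy map $\iota_1$ extends to a $U_v$-linear map $\gamma\colon M^{\tau'}\to M^\tau$. Let $\gamma^t$ be its adjoint.

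\begin{lemma}\label{lem:ihara}
We have $\gamma\gamma^t=U_v^2-1$. Under \textup{(Ih)}, the map $\gamma^t$ is surjective.
\end{lemma}
\begin{proof}
We have $U_v\iota_1=\iota_1T_v-\iota_2$. For the twisted pairing this gives
\[\langle\iota_1a,\iota_1b\rangle=\langle a,T_vb\rangle,\qquad\langle\iota_1a,U_v\iota_1b\rangle=\langle a,(T_v^2-q_v-1)b\rangle.\]
Hence $\gamma^t\gamma=T_vU_v-q_v-1=U_v^2-1$. So the formula holds on old forms, and on $v$-new forms both sides vanish. The surjectivity of $\gamma^t$ is the injectivity of $\gamma$ modulo $\varpi$, which is Ihara's lemma. It follows from strong approximation in the definite case. For Shimura curves it is \cite[Theorem 1.1]{MS21}, which has no restriction at $p$ and allows $v\mid p$. For modular curves it is Ihara's theorem.
\end{proof}

\section{Cohomology on the affine Grassmannian}\label{sec:grass}

In this section we work over $k$. The goal is Corollary~\ref{cor:model}, a vanishing and generation theorem for a finite type model of Kisin's moduli space. Tensor products of lattices are taken over the power series ring in $u$, and we write $\Lb=L/uL$.

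\subsection{Chains of lattices}
\begin{lemma}\label{lem:lines}
Let $B$ be a noetherian ring and let $Y\subset\PP^1_B$ be cut out by linear forms. For $m\geq0$, we have $H^1(Y,\sO(m))=0$, and $\Sym^m(B^2)\to H^0(Y,\sO(m))$ is surjective.
\end{lemma}
\begin{proof}
The functor $H^1$ is right exact on $\PP^1_B$. The sheaf $\sO_Y$ is a quotient of $\sO$, and its ideal is a quotient of a sum of copies of $\sO(-1)$.
\end{proof}

Put $L_0=k[[u]]^2$. Let $\Gr_N$ be the scheme of lattices $L\subset L_0$ with $\wedge^2L=u^N\wedge^2L_0$. It carries the very ample line bundle $\sO(1)=\det(L_0/L)$, generated by the Pl\"ucker coordinates. Let $X_N$ be the variety of chains $L_0\supset L_1\supset\dots\supset L_N$ in which each $\cQ_s=L_{s-1}/L_s$ is a line bundle killed by $u$. It is a $\PP^1$-bundle over $X_{N-1}$, and it maps onto $\Gr_N$.

\begin{lemma}\label{lem:rational}
The derived direct image of $\sO_{X_N}$ on $\Gr_N$ is $\sO_{\Gr_N}$.
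\end{lemma}
\begin{proof}
Choosing a basis of $L$ modulo a high power of $u$ gives a smooth cover of $\Gr_N$ by an open part of the scheme of matrices with determinant divisible by $u^N$. That scheme is defined by $N$ equations, and is smooth of codimension $N$ where the matrix is nonzero modulo $u$. The locus where the matrix is divisible exactly by $u^c$, with $c\ge1$, has codimension at least $4c+\max(N-2c,0)>N$. So it is a reduced complete intersection, and $\Gr_N$ is reduced.

The scheme of pairs $L\subset L_1$ is cut out in $\PP^1\times\Gr_N$ by linear forms and surjects onto $\Gr_N$. By Lemma~\ref{lem:lines} its structure sheaf has derived direct image $\sO_{\Gr_N}$. It is also a $\Gr_{N-1}$-bundle over $\PP^1$, so we conclude by induction.
\end{proof}

We say that a vector bundle on $X_N$ has \emph{weight at most $w$} if it has a filtration whose graded pieces are line bundles $\bigotimes_s\cQ_s^{a_s}$ with $\sum|a_s|\le w$. On a power of $X_N$ we make the same definition, summing over all the factors. Weights add under tensor products. There is an exact sequence
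\begin{equation}\label{eq:Lbar}
0\to\cQ_N\to\Lb_N\to\cQ_N^{-1}\to0.
\end{equation}
For $n\geq N$, the lattices $u^sL_{N-s}$ filter $L_N/u^nL_0$, with graded pieces $\cQ_N^{-1},\dots,\cQ_1^{-1}$, once each, and a trivial bundle. So $\Lb_N$, $L_N/u^nL_0$ and $L_0/L_N$ have weight at most one.

\begin{lemma}\label{lem:weight}
If $\mathcal G$ has weight at most $w$, then $H^h(\mathcal G)=0$ for $2h>w$.
\end{lemma}
\begin{proof}
Push forward along $X_N\to X_{N-1}$. The bundle $\cQ_N^a$ gives $\Sym^a\Lb_{N-1}$ in degree $0$ if $a\ge0$, nothing if $a=-1$, and the dual of $\Sym^{-a-2}\Lb_{N-1}$ in degree $1$ if $a\le-2$. By \eqref{eq:Lbar}, these are filtered by powers $\cQ_{N-1}^b$ with $|b|\le|a|$ in degree $0$, and $|b|\le|a|-2$ in degree $1$. The lemma follows by induction.
\end{proof}

This is an elementary substitute, valid in every characteristic, for the Borel--Weil--Bott theorem for loop groups at level zero (compare \cite{Tel98}). We need two facts about the extreme case $2h=w$. Fix $n\ge1$ and put $\mathcal U=L_N/u^nL_N$.

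\begin{lemma}\label{lem:border}
\begin{enumerate}
\item Let $\mathcal G$ be filtered by powers $\cQ_N^a$ with $|a|\le r$, and let $i>r$. Then $H^h(X_N,\mathcal G\otimes\wedge^i\mathcal U)=0$ for $2h\ge r+i$.
\item The algebra $\Gamma_N=\bigoplus_iH^i(X_N,\Sym^i\Lb_N\otimes\wedge^i\mathcal U)$ is generated by one element of degree one.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $n'$, the bundle $\mathcal U$ is a quotient of $\mathcal V_N=L_N/u^{n'}L_0$ with kernel of weight at most one. By Lemma~\ref{lem:weight}, the groups in question are quotients of those formed with $\mathcal V_N$.

(1) We prove the statement for $\mathcal V_N$. It suffices to show that
\[H^h\Big(X_N,\cQ_N^a\otimes\bigotimes_{s\in J}\cQ_s^{-1}\Big)=0\quad\text{if }J\subset\{1,\dots,N\},\ |a|<|J|,\ 2h\ge|a|+|J|.\]
We use induction on $N$, the case $N=0$ being vacuous. If $N\notin J$, pushing forward to $X_{N-1}$ preserves the hypotheses. Suppose $N\in J$. If $a>0$, the weight is $|a|+|J|-2$ and Lemma~\ref{lem:weight} applies. If $a=0$, the direct images vanish. If $a<0$, pushing forward lowers $h$, $|J|$ and the bound for $|a|$ by one each, so the hypotheses are again preserved.

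(2) Work on $X_{N+2}$ and put $\cQ=\cQ_{N+2}$. The extension $0\to\mathcal V_{N+2}\to\mathcal V_{N+1}\to\cQ\to0$ has a class $\theta\in H^1(\cQ^{-1}\otimes\mathcal V_{N+2})$. Its exterior powers give exact sequences
\[H^{i-1}(\cQ^{1-i}\otimes\wedge^{i-1}\mathcal V_{N+2})\xrightarrow{\ \theta\ }H^i(\cQ^{-i}\otimes\wedge^i\mathcal V_{N+2})\to H^i(\cQ^{-i}\otimes\wedge^i\mathcal V_{N+1}).\]
For $i\ge1$ the last group vanishes, by (1) applied on $X_{N+1}$. Hence $\Gamma'=\bigoplus_iH^i(X_{N+2},\cQ^{-i}\otimes\wedge^i\mathcal U)$ is generated by the image of $\theta$.

By Lemma~\ref{lem:rational}, $\Gamma_N$ can be computed on $\Gr_N$. So the embedding $\Gr_N\to\Gr_{N+2}$, $L\mapsto uL$, gives a homomorphism $\Gamma_{N+2}\to\Gamma_N$. Computing it on the divisor $\{L_{N+2}=uL_N\}\cong X_{N+1}$, where $\cQ^{-1}$ restricts to $\cQ_{N+1}$, we see that it factors through $\Gamma'$. It remains to show that it is surjective.

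For this we compute it on the divisor $\{L_2=uL_0\}\cong\PP^1\times X_N$, whose ideal sheaf is $\cQ_1\otimes\cQ_2^{-1}$. We need
\[H^{i+1}(X_{N+2},\cQ^a\otimes\cQ_1\otimes\cQ_2^{-1})=0\quad\text{for }|a|\le2i.\]
Push forward to $X_1=\PP^1$ as in Lemma~\ref{lem:weight}. The result is built from bundles $\cQ_1^{c+1}$ placed in degrees $h$, with $|c|\le2(i-h)+1$. Only $h=i$ can contribute to $H^{i+1}$, and then $c+1\ge0$, so $H^1(\cQ_1^{c+1})=0$.
\end{proof}

\subsection{Lattices stable under a Frobenius}
Let $\varphi$ be the substitution $u\mapsto u^p$, acting trivially on coefficients. Fix $f,N\ge1$. Let $X=X_N^f$, with factors indexed by $j\in\ZZ/f$, and let $L^j$ be the last lattice of the $j$-th chain. On $X$ and $\Gr_N^f$ we write $\sO(1)$ for the external product of the bundles $\sO(1)$, and we call products of Pl\"ucker coordinates of the factors again Pl\"ucker coordinates.

For $a,b$ large, let $S$ be the affine space of tuples $(A_j)$ in $u^{-a}M_2(k[[u]])/u^bM_2(k[[u]])$. Define
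\[Z=\{A_j\varphi^*L^{j-1}\subset L^j\text{ for all }j\}\subset S\times X.\]
It is a vector bundle over $X$. On $Z$ the $A_j$ induce maps $\Lb{}^{j-1}\to\Lb{}^j$, and we let $T$ be the trace of their composite.

\begin{proposition}\label{prop:Z}
For $m\ge0$, the bundle $\sO(m)$ has no higher cohomology on $Z$, and $H^0(Z,\sO(m))$ is generated over $k[S][T]$ by the products of $m$ Pl\"ucker coordinates.
\end{proposition}
\begin{proof}
\emph{Step 1: vanishing.} Put $P_j=\varphi^*L^{j-1}\otimes L^j$ and $P=\varphi^*L_0\otimes L_0$. By the residue pairing, $Z$ is the zero locus of a regular section of the dual of
\[\mathcal E=\bigoplus_jP_j/u^nP,\qquad n=a+N.\]
The quotient of $\varphi^*L^{j-1}$ by $u^{pN}\varphi^*L_0$ has a $u$-stable filtration by line bundles of weight at most one. Tensoring with $L^j$ gives pieces of weight at most two, and what remains of $P_j/u^nP$ has weight at most one. Thus $\mathcal E$ has weight at most two. The same argument applies to $P/P_j$. The Koszul resolution of $\sO_Z$ and Lemma~\ref{lem:weight} now give
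\begin{equation}\label{eq:Zvan}
H^h(Z,\mathcal G)=0\quad\text{if $\mathcal G$ has weight at most $w$ and }2h>w.
\end{equation}

\emph{Step 2: reduction to $m=0$.} Let $W=L_0/u^NL_0$ and $\mathcal V=L_N/u^NL_0$. Writing $D^s$ for divided powers, we have the exact complex
\[0\to D^N\mathcal V\to\dots\to\mathcal V\otimes\wedge^{N-1}W\to\wedge^NW\to\det(L_0/L_N)\to0.\]
Tensoring such complexes gives a resolution $\mathcal G_\bullet\to\sO(m)$ in which $\mathcal G_s$ has weight at most $s$, and $\mathcal G_0$ is trivial and maps onto the products of Pl\"ucker coordinates. By \eqref{eq:Zvan}, $H^h(Z,\mathcal G_s)=0$ for $h\ge\max(s,1)$. So $\sO(m)$ has no higher cohomology, and $H^0(Z,\mathcal G_0)\to H^0(Z,\sO(m))$ is onto. It remains to prove that $T$ generates $H^0(Z,\sO)$ over $k[S]$.

\emph{Step 3: functions.} Restrict the Koszul resolution to the origin of $S$. As $\sO_Z$ has no higher cohomology, we get an isomorphism of $\mathbb N^f$-graded algebras
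\[H^0(Z,\sO)\otimes_{k[S]}k\cong\mathcal H(\mathcal E),\qquad\text{where }\mathcal H(\mathcal E)=\bigoplus_iH^i(X,\wedge^i\mathcal E).\]
We claim that $\mathcal H(\mathcal E)$ is generated by one element of degree $(1,\dots,1)$. Granting this, $T$ is such a generator unless it comes from $k[S]$. But at the point $A_j=\operatorname{diag}(1,0)$ it takes the value $1$ on the lattices $\langle e_1,u^Ne_2\rangle$ and $0$ on the lattices $\langle u^Ne_1,e_2\rangle$. The proposition then follows from the graded Nakayama lemma.

To prove the claim we may assume that $k$ is algebraically closed. Let $\varphi_t(u)=tu^p$, and consider the family of bundles
\[\mathcal E_t=\bigoplus_j(\varphi_t^*L^{j-1}\otimes L^j)/u^n,\qquad t\in\mathbb A^1,\]
all of weight at most two. The surjection $\mathcal E_1\to\mathcal E$ has kernel $\bigoplus P/P_j$, so $\mathcal H(\mathcal E_1)\to\mathcal H(\mathcal E)$ is onto by Lemma~\ref{lem:weight}. By the same lemma, $\wedge^i\mathcal E_t$ has no cohomology above degree $i$, so $\mathcal H(\mathcal E_t)$ commutes with base change in $t$. If the claim holds for $\mathcal E_0$, it therefore holds for general $t$. The bundles $\mathcal E_t$ with $t\ne0$ are carried to one another by the substitutions $u\mapsto cu$. So it suffices to treat
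\[\mathcal E_0=\bigoplus_j\Lb{}^{j-1}\otimes\mathcal U^j,\qquad\mathcal U^j=L^j/u^nL^j,\]
where the tensor product is now that of vector bundles.

Pull back to $X_{N+1}^f$, where each $\Lb{}^j$ has a subbundle $\cQ_{N+1}^{-1}$ with quotient $\cQ_{N+1}$. The part of $\wedge^\bullet\mathcal E_0$ of degree $(i_j)$ is filtered by external products over $j$ of the bundles
\[\cQ_{N+1}^{a_{j+1}-b_{j+1}}\otimes\wedge^{a_j}\mathcal U\otimes\wedge^{b_j}\mathcal U,\qquad a_j+b_j=i_j.\]
Suppose that such a product has cohomology in degree $\sum i_j$. By Lemma~\ref{lem:weight}, we have $a_jb_j=0$ for all $j$, and the $j$-th factor has cohomology in degree $(i_j+i_{j+1})/2$. Push it to $X_N$ and apply Lemma~\ref{lem:border}(1). We find $i_{j+1}\ge i_j$ if $b_{j+1}=0$, and $i_{j+1}\ge i_j+2$ otherwise. Summing over $\ZZ/f$, all the $i_j$ are equal and all the $b_j$ vanish. So only the quotient of $\mathcal E_0$ given by $\Lb{}^j\to\cQ_{N+1}$ contributes, and $\mathcal H(\mathcal E_0)$ is the diagonal subalgebra of $\Gamma_N^{\otimes f}$. The claim follows from Lemma~\ref{lem:border}(2).
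\end{proof}

Now fix $e\ge1$ and $c\in k^\times$, with $b$ large in terms of $e$ and $N$. On $Z$, write $u^{(p-1)N}\det A_j=\sum_{s\ge0}\Delta_{j,s}u^s$. For $s\le e$ the $\Delta_{j,s}$ are restrictions of functions on $S$. Let $Z'\subset Z$ be defined by
\[\Delta_{j,s}=0\quad(s<e),\qquad\prod_j\Delta_{j,e}=c.\]
Let $\widetilde Z\to Z'$ parametrize chains of lattices from $L^j$ to $A_j\varphi^*L^{j-1}$ whose $e$ successive quotients are line bundles killed by $u$.

\begin{corollary}\label{cor:model}
Proposition~\ref{prop:Z} holds with $\widetilde Z$ in place of $Z$. It also holds for the scheme $\mathcal Z$ defined in the same way as $\widetilde Z$, with $\Gr_N^f$ in place of $X$.
\end{corollary}
\begin{proof}
By the dimension count in Lemma~\ref{lem:rational}, the $ef+1$ equations of $Z'$ form a regular sequence. They come from $S$, so their Koszul complex shows that $\sO(m)$ has no higher cohomology on $Z'$ and that its sections lift to $Z$. Locally, $\widetilde Z\to Z'$ is a smooth base change of $X_e^f\to\Gr_e^f$, and $\widetilde Z\to\mathcal Z$ is a flat base change of $X\to\Gr_N^f$. By Lemma~\ref{lem:rational}, neither map changes the cohomology of $\sO(m)$.
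\end{proof}

\section{Local deformation rings}\label{sec:local}

In this section we construct, for each label, a local deformation ring together with a modification and a square root of its dualizing sheaf.

\subsection{The Barsotti--Tate ring}\label{ss:BT}
Let $K/\QQ_p$ have residue degree $f$ and ramification index $e$. Let $G_\infty\subset G_K$ fix a compatible system of $p$-power roots of a uniformizer. We use two standard facts.
\begin{enumerate}
\item[(F1)] For a finite $\OO$-algebra $B$ killed by a power of $p$, Fontaine's functor, applied to $r(-1)$, identifies representations $r$ of $G_\infty$ on finite free $B$-modules with \'etale $\varphi$-modules. These are families of free $B((u))$-modules $(D_j)_{j\in\ZZ/f}$ with isomorphisms $\Phi_j\colon\varphi^*D_{j-1}\to D_j$.
\item[(F2)] As $p>2$, restriction to $G_\infty$ is an equivalence from finite flat representations of $G_K$ to torsion representations whose $\varphi$-module contains a Breuil--Kisin module of height at most one. The latter class is stable under subquotients. See \cite[Theorem 3.4.3]{Bre02}, \cite[\S2.3]{Kis06} and \cite{Kim11}.
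\end{enumerate}

Let $R^{\fl}$ parametrize the finite flat lifts of $\bar r$ whose determinant is $\epsilon$ on $G_\infty$. Let $\pi_{j,1},\dots,\pi_{j,e}\in\OO$ be the conjugates of the uniformizer above the $j$-th embedding of the residue field. Let $Y$ be the projective $R^\fl$-scheme which, modulo each power of the maximal ideal, parametrizes lattices $L^j\subset D_j$ together with chains
\[L^j=F_{j,0}\supset F_{j,1}\supset\dots\supset F_{j,e}=\Phi_j\varphi^*L^{j-1},\]
where $F_{j,s-1}/F_{j,s}$ is a line bundle killed by $u-\pi_{j,s}$. This is Kisin's moduli space \cite[(2.1.10)]{Kis09}, with the filtrations of Pappas and Rapoport \cite{PR05}.

The scheme $Y$ is formally smooth over $\OO$ at its closed points. Indeed, by (F1) and (F2), to lift an Artinian point it suffices to lift the chains one step at a time, then the isomorphisms $\varphi^*L^{j-1}\cong F_{j,e}$ with their determinant, and then the basis of the Galois representation. The map $Y\to\Spec R^\fl$ is an isomorphism after inverting $p$. This follows from \cite[(2.4.8)]{Kis09}, because a crystalline character is determined by its restriction to $G_\infty$, and because the $\pi_{j,s}$ are distinct for each $j$. So $Y$ has relative dimension $3+[K:\QQ_p]$, and $H^0(Y,\sO)$ is the normalization of $R^{\mathrm{BT}}$. The trace of $\Phi^f$ on $\Lb{}^j$ is a function on $Y$, equal to $T$ on the generic fibre \cite{Kis06}.

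Define the \emph{Hodge bundle} by $\sL=\bigotimes_j\det(L^j/F_{j,e})$, and put $\Yb=Y\otimes_\OO k$. Choose bases of the $D_j$ over the Artinian quotients of $R^\fl/\varpi$, compatibly, so that each $\det\Phi_j$ is $u^e$ times a unit. A rank one $\varphi$-module has only one lattice with this property. Hence the $L^j$ define a map from the formal completion of $\Yb$ to the $f$-th power of the affine Grassmannian of $\SL_2$, which is the union of the $u^{-N/2}\Gr_N$ for even $N$. This gives a line bundle $\sO(1)$ and Pl\"ucker coordinates on $\Yb$. As a vector bundle, $\varphi^*(L_0/L)$ is a sum of $p$ copies of $L_0/L$. Therefore
\begin{equation}\label{eq:hodge}
\sL|_{\Yb}\cong\sO(p-1).
\end{equation}

\begin{proposition}\label{prop:Y}
For $m\ge0$, the bundle $\sO(m)$ has no higher cohomology on $\Yb$, and $H^0(\Yb,\sO(m))$ is generated over $R^\fl[T]$ by the products of $m$ Pl\"ucker coordinates.
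\end{proposition}
\begin{proof}
Let $B$ be an Artinian quotient of $R^\fl/\varpi$, and let $Y_B$ be the fibre of $Y$ over $B$. We will factor the inclusion $Y_B\to\Yb$ through a flat base change of the scheme $\mathcal Z$ of Corollary~\ref{cor:model}.

After scaling the bases by $u^{-N/2}$ for a large even $N$, the lattices on $Y_B$ lie in $\Gr_N$. The matrices $A_j$ of the $\Phi_j$ then give a point of $S(B)$, for suitable $a$ and $b$, and a map $Y_B\to\mathcal Z_B$. Here we choose $c$ so that $\prod_j\Delta_{j,e}=c$ expresses that the determinant is $\epsilon$.

Let $B_\infty$ be a power series ring over the completed local ring of $S$, with a surjection onto $B$. Lift the $A_j$ to matrices in $u^{-a}M_2(B_\infty[[u]])$ representing the tautological point of $S$. For each Artinian quotient $B'$ of $B_\infty$ above $B$, (F1) gives a lift $r_{B'}$ of the representation of $G_\infty$ over $B$. We choose the bases of these lifts compatibly.

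Let $B''$ be the image of $B'$ in $H^0(\mathcal Z_{B'},\sO)$. It injects into the ring $C$ of some finite subscheme of $\mathcal Z_{B'}$. The representation $r_{B'}\otimes C$ has height at most one and determinant $\epsilon$, hence so does its subrepresentation $r_{B'}\otimes B''$. By (F2) the latter extends uniquely to a finite flat lift of $\bar r$. With the lattices and chains, this defines morphisms $\mathcal Z_{B'}\to\Yb$, compatible as $B'$ varies. By the uniqueness in (F2), the composite
\[Y_B\to\mathcal Z_{B'}\to\Yb\]
is the inclusion. These morphisms respect $T$. They also respect $\sO(1)$, since changing the reference lattice changes it by a line bundle from $B''$, and these can be trivialized compatibly.

By the theorem on formal functions, the restriction $H^i(\Yb,\sO(m))\to H^i(Y_B,\sO(m))$ factors through $H^i(\mathcal Z,\sO(m))\otimes_{k[S]}B_\infty$. By Corollary~\ref{cor:model}, it is zero for $i>0$, and for $i=0$ its image lies in the $B[T]$-span of the products of Pl\"ucker coordinates. As $B$ is arbitrary, a second application of the theorem on formal functions finishes the proof.
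\end{proof}

\begin{lemma}\label{lem:KS}
The dualizing sheaf of $Y$ is isomorphic to $\sL^2$.
\end{lemma}
\begin{proof}
Since $H^1(\Yb,\sO)=0$, it suffices to prove this on $\Yb$. By formal smoothness, the dualizing sheaf is the inverse determinant of the sheaf of continuous derivations. We compute this on each $Y_B$, compatibly in $B$.

Put $\mathfrak g=\bigoplus_j\mathfrak{sl}(L^j)$. Let $\mathcal T$ be the sheaf of first order deformations of $(\Phi_j,F_{j,\bullet})$ which keep the modules $L^j$ and the determinants of the $\Phi_j$ constant. Transporting $F_{j,\bullet}$ by $\Phi_j^{-1}$ gives an increasing chain starting at $\varphi^*L^{j-1}$. So there is an exact sequence
\[0\to\mathfrak g\to\mathcal T\to\mathcal T'\to0,\]
where $\mathcal T'$ is the tangent bundle of the space of such chains. That space is an iterated $\PP^1$-bundle with tautological subbundles $F_{j,s-1}/F_{j,s}$, so $\det\mathcal T'\cong\sL^{-2}$.

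Infinitesimal automorphisms of the $L^j$ give a map $\partial\colon\mathfrak g\to\mathcal T$. For large $b$, its restriction to $u^b\mathfrak g$ is $\xi\mapsto\xi-\Phi\varphi(\xi)\Phi^{-1}$, which is a bijection of $u^b\mathfrak g$. The deformations of $(L^j,\Phi_j,F_{j,\bullet})$ are therefore governed by the complex of vector bundles
\[\mathfrak g/u^b\mathfrak g\to\mathcal T/u^b\mathfrak g.\]
In particular, locally on $Y_B$ every first order deformation can be represented by changing the matrices $A_j$ by Laurent polynomials. Its $\varphi$-module is then defined over a finite square-zero extension of $B$. By (F1) and (F2), as in the previous proof, a deformation of a point of $\Yb$ is such a deformation together with a deformation of the basis of the Galois representation. The basis contributes the trivial bundle $\mathfrak{sl}_2\otimes\sO$. In the determinant the two copies of $\mathfrak g/u^b\mathfrak g$ cancel, leaving $\det\mathcal T'\cong\sL^{-2}$.
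\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Proposition~\ref{prop:Y}, \eqref{eq:hodge} and Nakayama's lemma, the bundles $\sL^m$ with $m\ge0$ have no higher cohomology on $Y$, and their sections commute with reduction modulo $\varpi$. Hence $H^0(Y,\sO)=R^{\mathrm{BT}}[T]$. By Grothendieck duality and Lemma~\ref{lem:KS}, the dualizing complex of this ring is a shift of $R\Gamma(Y,\sL^2)$. This lies in a single degree, so the ring is Cohen--Macaulay.
\end{proof}

In particular the connected components of the closed fibre are the level sets of $T$. This recovers the connectedness of the non-ordinary locus conjectured by Kisin and proved in \cite{Ima10,Hel11}. The next lemma uses the description of Kisin varieties by trees, which appears in \cite{Hel09}.

\begin{lemma}\label{lem:paving}
The geometric closed fibre of $Y\to\Spec R^\fl$ has $H^1(-,\ZZ/2)=0$.
\end{lemma}
\begin{proof}
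Let $\mathcal C$ be the variety of tuples $(L^j)$ over $\bar k$. The closed fibre maps onto $\mathcal C$, and the fibres of this map are Springer fibres, which are connected and paved by affine spaces \cite{Spa76}. So it suffices to stratify $\mathcal C$ by varieties with no compactly supported cohomology in odd degrees.

Let $\mathscr B_j$ be the Bruhat--Tits tree of $D_j\otimes\bar k$, viewed as a metric space. The points of $\mathcal C$ are the tuples of vertices $x_j\in\mathscr B_j$, of prescribed parities, with
\begin{equation}\label{eq:tree}
\operatorname{dist}(x_j,\Phi_jx_{j-1})\le e.
\end{equation}
The map $\Phi_j$ embeds $\mathscr B_{j-1}$ as a closed subtree of $\mathscr B_j$ and multiplies distances by $p$. Projection to this subtree, followed by $\Phi_j^{-1}$, is a contraction $\mathscr B_j\to\mathscr B_{j-1}$. So there are points $o_j\in\mathscr B_j$ such that $\Phi_jo_{j-1}$ is the projection of $o_j$. Every path from $o_j$ to a point $\Phi_jx_{j-1}$ passes through $\Phi_jo_{j-1}$.

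Stratify $\mathcal C$ by the distances from the $o_j$ to the $x_j$. To give $x_j$ at a fixed distance is to give the direction in which the path from $o_j$ leaves each vertex that it meets. There is a $\PP^1$ of choices at $o_j$, if $o_j$ is a vertex different from $x_j$, and an $\mathbb A^1$ of choices at each later vertex. On a nonempty stratum, \eqref{eq:tree} says that the paths from $o_j$ to $x_j$ and to $\Phi_jx_{j-1}$ agree up to a fixed distance. The direction of the second path at distance $s$ from $o_j$ is an algebraic function of the choices made for $x_{j-1}$ at distances at most $s/p$ from $o_{j-1}$.

Make all the choices in order of increasing distance. At distance zero we get a subvariety of a product of projective lines, defined by fixing some coordinates and identifying others by linear isomorphisms. It is a disjoint union of products of projective lines. Each choice at positive distance is either free or determined by earlier ones. So the stratum is an iterated $\mathbb A^1$-bundle over such a union.
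\end{proof}

For $v$ labelled $\fl$, we let $R_v^\fl$ be the local factor of $R^{\mathrm{BT}}[T]$ on which $T\equiv a_v(\ff)$, and we let $Y_v^\fl$ be the corresponding component of $Y$.

\subsection{The Steinberg and Iwahori rings}\label{ss:Iw}
The rings below were studied in \cite{Sno18,Man21,BKM2}. We give a uniform treatment. Let $v\mid\nn$, put $d=d_v$, and let $R_v^\square$ be the lifting ring of $\rb|_{G_v}$ with determinant $\epsilon$. Put $\Lambda=\OO[[x]]$ and $U=a_v(\ff)(1+x)$, and let $\chi$ be the unramified character sending Frobenius to $U$. As $a_v(\ff)=\pm1$, the element $U^2-1$ is $x$ times a unit. Let
\[Y_v^\Iw\subset\PP^1_{R_v^\square[[x]]}\]
be the scheme of lines on which $G_v$ acts by $\epsilon\chi^{-1}$. It is cut out by linear forms. Its closed fibre is $\PP^1$ if $v$ is trivial, and a reduced point otherwise.

Given the line and a complement, a point of $Y_v^\Iw$ is a cocycle valued in $\epsilon\chi^{-2}$. By local duality, $H^2(G_v,\Lambda(\epsilon\chi^{-2}))=\Lambda/x$. By the Euler characteristic formula, the cocycles over any $\Lambda$-algebra are therefore the kernel of the base change of a map
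\[\Lambda^{d+2}\to\Lambda,\qquad(y,z_0,\dots,z_d)\mapsto xy.\]
Where $x=0$, the coordinate $y$ is a Bockstein map, namely the cup product with an unramified character. So it is the valuation of the Kummer class, up to a unit.

Changing the complement translates the cocycle by a coboundary. Thus the formal completion of $Y_v^\Iw$ is the hypersurface $xy=0$ in a completed torsor under $\sO(-2)^{d+2}$ over $\PP^1_\Lambda$, and $y$ is a section of $\sO(-2)$. Put
\[Y_v^\st=\{x=0\},\qquad Y_v^\old=\{y=0\}.\]
Both are formally smooth over $\OO$ of relative dimension $d+3$, though the second may be empty. The ambient space has canonical bundle $\sO(2d+2)$. By adjunction, the dualizing sheaf of $Y_v^\bullet$ is $\sL^2$, where
\begin{equation}\label{eq:L}
\sL=\sO(d+1)\ \text{ on }Y_v^\st,\qquad\sL=\sO(d)\ \text{ on }Y_v^\Iw\text{ and }Y_v^\old.
\end{equation}

Put $R_v^\bullet=H^0(Y_v^\bullet,\sO)$. By Lemma~\ref{lem:lines}, it is a reduced $\OO$-flat quotient of $R_v^\square[[x]]$, and for $m\ge0$ restriction gives
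\begin{equation}\label{eq:fibre}
H^0(Y_v^\bullet,\sL^m)\otimes_{R_v^\bullet}k\cong H^0(\text{closed fibre},\sL^m).
\end{equation}
In characteristic zero, the points with $y=0$ are those which are unramified (if $v\nmid p$) or crystalline (if $v\mid p$). For $v\nmid p$ it follows that $R_v^\old$ is the unramified lifting ring with a root $U$ of the characteristic polynomial of Frobenius adjoined, since both rings are reduced and flat and have the same points.

\subsection{Products}\label{ss:products}
Fix a type $\tau$ for which the rings $R_v^\tau$ are nonzero, and let
\[R_\infty^\tau=\Big(\widehat\bigotimes_{v\in\Sigma}R_v^\tau\Big)[[x_1,\dots,x_g]].\]
Let $Y^\tau\to\Spec R_\infty^\tau$ be the fibre product of the base changes of the $Y_v^\tau$, and let $\sL$ be the tensor product of the local line bundles. The scheme $Y^\tau$ is reduced and Gorenstein. It is regular unless some place labelled $\Iw$ has $R_v^\old\ne0$.

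\begin{proposition}\label{prop:product}
\begin{enumerate}
\item $R_\infty^\tau$ is reduced and Cohen--Macaulay, with dualizing module $H^0(Y^\tau,\sL^2)$.
\item $\sL$ is globally generated, and $H^0(\sL)\otimes H^0(\sL)\to H^0(\sL^2)$ is surjective.
\item The Picard group of $Y^\tau$ has no $2$-torsion.
\item $Y^\tau\to\Spec R_\infty^\tau$ is an isomorphism outside a closed subset of codimension at least two in $Y^\tau$.
\end{enumerate}
\end{proposition}
\begin{proof}
For each $Y_v^\tau$, the powers of $\sL$ have no higher cohomology and (2) holds, by Proposition~\ref{prop:Y} or Lemma~\ref{lem:lines}. The modules of sections are $\OO$-flat, so by the K\"unneth formula $R\Gamma(Y^\tau,\sL^m)$ is their completed tensor product, with the variables $x_i$ adjoined. This gives (2), and (1) follows by duality.

The geometric closed fibre of $Y^\tau$ is connected and has $H^1(-,\ZZ/2)=0$, by Lemma~\ref{lem:paving}. By proper base change, $H^1(Y^\tau,\mu_2)=H^1(k,\mu_2)$, which comes from units. The Kummer sequence gives (3).

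It suffices to check (4) for each $v$. For the label $\fl$, the map is an isomorphism after inverting $p$. The divisor $\varpi=0$ is regular and connected, hence irreducible, and it surjects onto $\Spec R_v^\fl/\varpi$. Since $R_v^\fl$ is normal, the map is an isomorphism at its generic point. For the other labels, the map is an isomorphism where the Galois representation is not scalar. The scalar locus has dimension at most $2$, while $Y_v^\tau$ has dimension $d_v+4$.
\end{proof}

\section{The patched module and the main theorems}\label{sec:global}

\subsection{Patching}\label{ss:patching}
Take the $\Sigma$-framed deformation ring of $\rb$, unramified outside $\Sigma$ and with determinant $\epsilon$. Extend scalars from the local lifting rings to the $R_v^\tau$, and set the framing variables to zero. This defines $R^\tau$, and in particular $R^Q$.

\begin{proposition}\label{prop:patch}
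There are an integer $g$, a power series ring $S_\infty$ over $\OO$ with augmentation ideal $\mathfrak a$, and for each type $\tau$ an $R_\infty^\tau$-module $M_\infty^\tau$, with the following properties.
\begin{enumerate}
\item The $R_\infty^\tau$ are $S_\infty$-algebras, compatibly with the quotient maps between them. Those which are nonzero have the same dimension as $S_\infty$.
\item $M_\infty^\tau$ is finite free over $S_\infty$, with a perfect $S_\infty$-valued pairing for which $R_\infty^\tau$ is self-adjoint.
\item There are surjections $R_\infty^\tau/\mathfrak a\to R^\tau\to\TT^\tau$ and a compatible isomorphism $M_\infty^\tau/\mathfrak a\cong M^\tau$.
\item The maps $\gamma$ of Lemma~\ref{lem:ihara} lift to the patched modules, with $\gamma\gamma^t=U_v^2-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
This is the Taylor--Wiles--Kisin construction \cite[\S3]{Kis09}, with the pairings patched as in \cite[\S4]{Man21}. See also \cite[\S4]{MS21}, where $p$ may ramify. We apply it to the finitely many types at once, choosing the $S_\infty$-algebra structure on the ring with label $\Iw$ at every $v\mid\nn$, of which the others are quotients.

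The construction uses two properties of the local rings. The first is that they have relative dimension $3+d_v$. The second is that they act on the framed modules at each Taylor--Wiles level, with $T$ and $U$ acting as $T_v$ and $U_v$. As these modules are $\OO$-flat, this can be checked after inverting $p$, one newform at a time. It then follows from local--global compatibility (see \cite{Kis08,Ski09} for $v\mid p$) and the description of $R_v^\old$ in \S\ref{ss:Iw}.
\end{proof}

\begin{lemma}\label{lem:support}
The module $M_\infty^\tau$ has rank one at every generic point of $\Spec R_\infty^\tau$.
\end{lemma}
\begin{proof}
An irreducible component is given by a choice of $\st$ or $\old$ at each place labelled $\Iw$. We use \cite[Th\'eor\`eme 3.2.2]{BD14}, which holds under (TW). It states that local lifts of $\rb$ with determinant $\epsilon$, potentially semistable of weights $\{0,1\}$ above $p$, can be matched by a modular lift of parallel weight two and determinant $\epsilon$. The modular lift has the same inertial types and monodromy, is potentially ordinary at the same places above $p$, and has the same residual subcharacter at the potentially ordinary and Steinberg places.

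Apply this to local lifts on the chosen component which lie on no other. By the Jacquet--Langlands correspondence, we get a point of $\Spec\TT^\tau[1/p]$ on that component. An automorphic point lies on only one component: we have $y\ne0$ at a Steinberg place, and $x\ne0$ at an unramified place because the local component is generic. The support of the maximal Cohen--Macaulay module $M_\infty^\tau$ is a union of components, so it contains the chosen one. The fibre of $M_\infty^\tau$ at our point is one-dimensional, so the rank is one.
\end{proof}

So $R_\infty^\tau$ acts faithfully on $M_\infty^\tau$. It is therefore finite over $S_\infty$, and free because it is Cohen--Macaulay. We identify its dualizing module with $\omega^\tau=\Hom_{S_\infty}(R_\infty^\tau,S_\infty)$. The pairing defines
\[\beta^\tau\colon M_\infty^\tau\otimes M_\infty^\tau\to\omega^\tau,\qquad\beta^\tau(a,b)(r)=\langle ra,b\rangle,\]
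and $\beta^\tau$ identifies $M_\infty^\tau$ with $\Hom_{R_\infty^\tau}(M_\infty^\tau,\omega^\tau)$.

\subsection{Structure of the patched module}
\begin{theorem}\label{thm:module}
Suppose that $Y^\tau$ is regular, or that \textup{(Ih)} holds for the set of places labelled $\st$. Then $M_\infty^\tau\cong H^0(Y^\tau,\sL)$, and $\beta^\tau$ is surjective.
\end{theorem}
\begin{proof}
We drop $\tau$ from the notation.

\emph{The regular case.} This is the argument of \cite{Man21}. The ring $R_\infty$ is a normal domain and $M_\infty$ is reflexive of rank one. By Proposition~\ref{prop:product}(4), $M_\infty=H^0(Y,\mathscr M)$ for a line bundle $\mathscr M$, and $\beta$ is induced by an isomorphism $\mathscr M^2\cong\sL^2$. By part (3) of that proposition $\mathscr M\cong\sL$, and by part (2) $\beta$ is surjective.

\emph{Surjectivity in general.} Let $J$ be the set of places labelled $\Iw$ with $R_v^\old\ne0$. Change their labels to $\old$, and mark the resulting objects with a prime. Then $Y'$ is regular, so $\beta'$ is surjective. Composing the level raising maps gives $\gamma\colon M_\infty'\to M_\infty$ with
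\[\gamma\gamma^t=\Delta,\qquad\Delta=\prod_{v\in J}(U_v^2-1).\]
The map $\gamma^t$ is surjective, by Lemma~\ref{lem:ihara} and Nakayama's lemma. We view $\omega'$ as the submodule of $\omega$ killed by the kernel of $R_\infty\to R_\infty'$. As $\Delta$ kills that kernel, $\Delta\omega\subset\omega'$. On the other hand
\[\Delta\beta(a,b)=\beta'(\gamma^ta,\gamma^tb),\]
so $\Delta\cdot\operatorname{im}\beta=\omega'$. It follows that $\omega=\operatorname{im}\beta+\omega[\Delta]$.

A section in $\omega=H^0(Y,\sL^2)$ which is killed by $\Delta$ vanishes on $Y'$. By \eqref{eq:L} and \eqref{eq:fibre}, the restriction $H^0(Y,\sL^2)\to H^0(Y',\sL^2)$ is an isomorphism modulo the maximal ideal $\mm_\infty$ of $R_\infty$. So $\omega[\Delta]\subset\mm_\infty\omega$, and $\beta$ is surjective by Nakayama's lemma.

\emph{The module in general.} We can now regard $M_\infty$ and $\omega$ as fractional ideals with $M_\infty^2=\omega$. The sheaf $\mathscr M=M_\infty\sO_Y$ has square $\omega\sO_Y\cong\sL^2$. It is therefore invertible, and isomorphic to $\sL$. Finally,
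\[M_\infty\subset H^0(Y,\mathscr M)\subset\Hom_{R_\infty}(M_\infty,\omega)=M_\infty.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:end}
Under the hypotheses of Theorem~\ref{thm:module}, we have
\[R_\infty^\tau/\mathfrak a=R^\tau=\TT^\tau=\End_{\TT^\tau}(M^\tau).\]
\end{corollary}
\begin{proof}
The $S_\infty$-dual of $\beta^\tau$ is the action map $R_\infty^\tau\to\End_{S_\infty}(M_\infty^\tau)$, which is thus split injective over $S_\infty$. So $R_\infty^\tau/\mathfrak a\to\End_\OO(M^\tau)$ is injective with saturated image. This image is $\TT^\tau$, and $\End_{\TT^\tau}(M^\tau)$ is contained in $\TT^\tau[1/p]$.
\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem~\ref{A}]
(3) The first assertion is Corollary~\ref{cor:end}. It shows that $\varpi^ne_\ff$ preserves $M_Q$ if and only if it lies in $\TT^Q$, which is the second.

(1) The ring $R_\infty^Q/\mathfrak a$ is finite flat over $\OO$. By Lemma~\ref{lem:support}, its map onto $\TT^Q$ has nilpotent kernel. It suffices to show that this map is an isomorphism at each point of the generic fibre. Such a point is automorphic, so it lies on a single component $\Spec R_\infty^\tau$, where $\tau$ has no label $\Iw$. Near this point, $R_\infty^Q/\mathfrak a$ agrees with $R_\infty^\tau/\mathfrak a$, and $\TT^Q$ agrees with $\TT^\tau$ by the Jacquet--Langlands correspondence. Since $Y^\tau$ is regular, Corollary~\ref{cor:end} applies. Thus $R_\infty^Q/\mathfrak a=R^Q=\TT^Q$.

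(2) Write $\TT,\omega,Y$ for the objects attached to $Q$, and $\TT',\omega',Y'$ for those attached to $Q\cup\{v\}$. By (1), $\TT^*=\omega/\mathfrak a$ and $\TT'^*=\omega'/\mathfrak a$. The length of $\Psi(\TT)=\OO/\lambda_\ff(\TT[\mathfrak p])$ is the colength of the submodule generated by $\lambda_\ff\in\TT^*$ in
\[(\TT[\mathfrak p])^*=(\omega\otimes_{\lambda_\ff}\OO)^{\mathrm{tf}}.\]
The same holds for $\TT'$, and the inclusion $\TT'^*\subset\TT^*$ preserves $\lambda_\ff$. So the difference of the two lengths is the length of the cokernel of
\begin{equation}\label{eq:last}
(\omega'\otimes_{\lambda_\ff}\OO)^{\mathrm{tf}}\to(\omega\otimes_{\lambda_\ff}\OO)^{\mathrm{tf}}.
\end{equation}
By properness, $\lambda_\ff$ lifts to a point $\xi\in Y'(\OO)\subset Y(\OO)$. At its generic point, both modifications are isomorphisms. The dualizing sheaves of $Y'$ and $Y$ are generated by $\omega'$ and $\omega$. Hence \eqref{eq:last} is the map $\xi^*\omega_{Y'}\to\xi^*\omega_Y$. In the coordinates at $v$, the scheme $Y$ is $\{xy=0\}$ and $Y'$ is $\{x=0\}$, so $\omega_{Y'}=y\,\omega_Y$. The cokernel is therefore $\OO/y(\xi)$. By \S\ref{ss:Iw}, its length is $c_v$.
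\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\mu_v(m)$ be the minimal number of generators of $H^0(Y_v,\sL^m)$ over $R_v$, and put $\mu_v=\mu_v(1)$. By Theorem~\ref{thm:module} and Corollary~\ref{cor:end},
\[\dim_kM_Q/\mm M_Q=\prod_v\mu_v(1),\qquad\dim_k(\TT^Q)^*/\mm(\TT^Q)^*=\prod_v\mu_v(2).\]
Let $v\mid\nn$. By \eqref{eq:L} and \eqref{eq:fibre}, $\mu_v(m)=1$ if $v$ is non-trivial. If $v$ is trivial, then $\mu_v(m)=m(d_v+1)+1$ for $v\in Q$, and $\mu_v(m)=md_v+1$ for $v\notin Q$.

Let $v$ have label $\fl$. If $\delta_v=0$, the Kisin variety is a single point. A Pl\"ucker coordinate which does not vanish there trivializes $\sO(1)$, so $\sL$ is trivial and $\mu_v(m)=1$. In general, \eqref{eq:hodge} shows that $\mu_v(m)$ is at least the value at $m(p-1)$ of the Hilbert function of the Kisin variety in its Pl\"ucker embedding. This value is at least $\binom{\delta_v+m(p-1)}{\delta_v}$.

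This proves the formulas. It also shows that each of the two products equals $1$ exactly when condition (3) holds. The first equals $1$ exactly when $M_Q$ is free, and the second exactly when $\TT^Q$ is Gorenstein.
\end{proof}

\end{document}
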